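\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ak}{\mathcal A}
\newcommand{\Ck}{\mathcal C}
\newcommand{\Fk}{\mathcal F}
\newcommand{\Nk}{\mathcal N}
\newcommand{\e}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\bz}{\mathbf z}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Optimal fractal uncertainty]{The optimal fractal uncertainty principle for Cantor sets with an irrational dilation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N=M^k$, and let $\Ck_k$ be the set of integers in $[0,N)$ whose base $M$ digits belong to a fixed alphabet with $M^\delta$ letters, $0<\delta<1$. We study the matrix with entries $N^{-1/2}\exp(2\pi i\alpha xy/N)$, where $x,y\in\Ck_k$. Dyatlov conjectured that for generic $\alpha$ its norm is $O(N^{-\beta})$, with an exponent $\beta>\max(0,\frac12-\delta)$ that depends only on $\delta$. We prove that for every irrational $\alpha$ the norm is $N^{-(1-\delta)/2+o(1)}$, which is the smallest order possible. For two Cantor sets in multiplicatively independent bases we obtain the optimal exponent for every $\alpha>0$. The proof uses Schatten norms and a covering estimate of Erd\H{o}s--Kahane type.
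\end{abstract}

\maketitle

\section{Introduction and statement of results}

Write $\e(t)=\exp(2\pi i t)$. For $0<h<1$ the semiclassical Fourier transform is the unitary operator on $L^2(\R)$ given by
$$
\Fk_h g(x)=h^{-1/2}\int_\R \e(-xy/h)\,g(y)\,dy .
$$
Let $K(h)$ denote the $h$-neighbourhood of a set $K\subset\R$. Two compact sets $K_1,K_2$ obey a \emph{fractal uncertainty principle} (FUP) with exponent $\beta$ if
\begin{equation}\label{fup}
\bigl\|\one_{K_1(h)}\,\Fk_h\,\one_{K_2(h)}\bigr\|=O(h^\beta),\qquad h\to0 .
\end{equation}
For Ahlfors regular sets of dimension $\delta\in(0,1)$, unitarity and a volume bound give the \emph{trivial exponent} $\max(0,\frac12-\delta)$. A function supported on one interval of length about $h$ shows that $\beta$ cannot exceed $\frac{1-\delta}2$. Improvements of the trivial exponent lead to spectral gaps for open quantum systems; the survey \cite{Dy} describes this and other applications.

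We work with Cantor sets defined by digit restrictions. Given an integer $M\ge2$ and a non-empty alphabet $\Ak\subset\{0,\dots,M-1\}$, put
$$
\Ck_k(M,\Ak)=\Bigl\{\sum_{j=0}^{k-1}a_jM^j:\ a_j\in\Ak\Bigr\}.
$$
Fix two pairs $(M_1,\Ak_1)$ and $(M_2,\Ak_2)$, and let
$$
\delta_i=\frac{\log|\Ak_i|}{\log M_i},\qquad \delta=\max(\delta_1,\delta_2).
$$
For $k\ge0$ let $N=M_1^k$, and let $l$ be the least integer with $M_2^l\ge N$. Thus $l=k$ when the bases coincide. For a \emph{dilation} $\alpha>0$, the discrete counterpart of the norm in \eqref{fup} is the operator norm
$$
R_k(\alpha)=N^{-1/2}\,\Bigl\|\bigl(\e(\alpha xy/N)\bigr)_{x\in\Ck_k(M_1,\Ak_1),\ y\in\Ck_l(M_2,\Ak_2)}\Bigr\| .
$$
Looking at one row or one column, we see that
\begin{equation}\label{lower}
R_k(\alpha)\ge N^{-(1-\delta)/2}.
\end{equation}
The subject of this paper is when \eqref{lower} gives the true order of $R_k(\alpha)$.

\subsection{Historical background}
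The FUP was introduced by Dyatlov and Zahl \cite{DZ}. For regular sets of dimension $\delta\in(0,1)$, Bourgain and Dyatlov \cite{BD} proved it with some $\beta>0$, and Dyatlov and Jin \cite{DJ18} with some $\beta>\frac12-\delta$. Jin and Zhang \cite{JZ} made the first of these results explicit, and Cohen \cite{Co} extended it to higher dimensions. In all these works the gain over the trivial exponent depends on the regularity or porosity constants of the sets, and it tends to zero as the constants deteriorate.

The discrete problem with $M_1=M_2=M$, $\Ak_1=\Ak_2$ and $\alpha=1$ was studied by Dyatlov and Jin \cite{DJ17}, in connection with open quantum baker's maps. They showed that $R_k(1)$ is submultiplicative in $k$ and that the trivial exponent can always be improved. They also found that the answer is very sensitive to the alphabet. For some special alphabets the exponent equals $\frac{1-\delta}{2}$. For others, with $\delta$ staying away from $0$ and $1$, the gain over the trivial exponent tends to zero as $M\to\infty$. Eswarathasan and Han \cite{EH} reached the exponent $\frac12-\frac34\delta-\eps$ for most alphabets of dimension $\delta<\frac23$, when $M$ is large.

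A dilation $\alpha\ne1$ appears as soon as $1/h$ is not a power of $M$. One expects it to destroy the arithmetic coincidences behind the bad examples. This expectation was formulated in \cite[Section 4]{Dy}.

\begin{conj}[Dyatlov]Let $M_1=M_2=M$, $\Ak_1=\Ak_2$ and $0<\delta<1$. There is $\beta>\max(0,\frac12-\delta)$, depending only on $\delta$, such that $R_k(\alpha)=O(N^{-\beta})$ for generic $\alpha\in[1,M]$.
\end{conj}

To our knowledge the conjecture has remained open. For sums and intersections of Cantor sets, the corresponding absence of resonance is well understood. It holds for irrational dilations and for multiplicatively independent bases, by the work of Hochman \cite{Ho}, Shmerkin \cite{Sh} and Wu \cite{Wu}. Those theorems concern positive measures, whereas $R_k(\alpha)$ is a supremum over functions with arbitrary phases.

One of our estimates has a counterpart in the study of Fourier decay. Erd\H{o}s \cite{Er} and Kahane \cite{Ka} observed that a large Fourier coefficient of a Bernoulli convolution forces a geometric progression to stay close to the integers most of the time. At most steps the next integer is then determined by the previous ones, so the bad parameters fit into very few intervals. Solomyak \cite{So} recently ran this argument for homogeneous self-similar measures in $\R^d$, removing the effect of the rotations by passing to norms. Counting of the same kind shows that large Fourier coefficients are sparse; see Kaufman \cite{Kau}, and Tsujii \cite{Ts} and Khalil \cite{Kh} for more general measures.

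\subsection{Statement of new results}

\begin{theorem}\label{th1}
Suppose that $M_1=M_2$ and that $\alpha>0$ is irrational. For every $\eps>0$ there is $C>0$ such that
\begin{equation}\label{main}
N^{-(1-\delta)/2}\le R_k(\alpha)\le C N^{-(1-\delta)/2+\eps}\qquad\text{for all }k\ge0 .
\end{equation}
The same estimate, with the same $C$, holds for all dilations in a neighbourhood of $\alpha$, which depends on $\eps$.
\end{theorem}

\begin{theorem}\label{th2}
Suppose that $\log M_1/\log M_2$ is irrational. Then for every $\eps>0$ the estimate \eqref{main} holds for all $\alpha>0$, with $C$ uniform on compact subsets of $(0,\infty)$.
\end{theorem}

\begin{remark}
(a) Theorem \ref{th1} proves Dyatlov's conjecture with any $\beta<\frac{1-\delta}2$, and only rational $\alpha$ can be exceptional. By the examples in \cite{DJ17}, the irrationality assumption cannot be dropped.

(b) If $\Ak_1=\Ak_2$ and $n=|\Ak_1|^k$, the theorem says that the $n\times n$ matrix $(\e(\alpha xy/N))$ has norm $n^{1/2+o(1)}$. This is the order for a matrix with independent random phases.

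(c) We argue by contradiction and obtain no explicit value of $C$.
\end{remark}

The outer scheme of the proof is taken from Shmerkin \cite{Sh}, with Schatten norms in place of $L^q$ norms. These norms are submultiplicative in the scale, so they have a growth exponent. If the exponent is too large, we show that two adjacent ranges of scales lose a power when they are put together, which is absurd. At the end we let $q\to\infty$.

The loss comes from a covering estimate of Erd\H{o}s--Kahane type for the function which measures the overlap between a dominant singular subspace and its modulations. We show that the points where this function is large have essentially one choice for most of their digits. Since there is no product formula for the function, we have to find another penalty for each branching of the digits. As in \cite{So}, the information that we cannot control enters through isometries and disappears when we take norms. Repeated self-convolution is used to smooth a measure at the scales where it branches; this device is due to Bourgain \cite{Bo} and Hochman \cite{Ho}. No inverse theorem is needed.

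\subsection{Application: the continuous uncertainty principle}
Consider the Cantor sets $K_i=\{\sum_{j\ge1}a_jM_i^{-j}: a_j\in\Ak_i\}$, $i=1,2$.

\begin{corollary}
The estimate \eqref{fup} holds with every $\beta<\frac{1-\delta}{2}$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\log M_1/\log M_2$ is irrational, and $h\to0$ without restriction;
\item[(ii)] $M_1=M_2=M$, and $h=\alpha^{-1}M^{-k}$ with $\alpha>0$ a fixed irrational number.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (i), choose $k$ with $M_1^k\le 1/h<M_1^{k+1}$ and put $\alpha=1/(hM_2^l)$, so that $\alpha\in[1/M_2,M_1]$. In both cases we can write the points of $K_1(h)$ as $x/N+hx_1$ and the points of $K_2(h)$ as $y/M_2^l+hy_1$. Here $x\in\Ck_k(M_1,\Ak_1)$, $y\in\Ck_l(M_2,\Ak_2)$ and $x_1,y_1=O(1)$. Fix a measurable choice of these representations. For fixed $x_1,y_1$, the kernel of $\Fk_h$ equals $h^{-1/2}\e(-\alpha xy/N)$ times a unimodular function of $x$ and a unimodular function of $y$. Integrating in $x_1,y_1$ and using the Cauchy--Schwarz inequality, we bound the left side of \eqref{fup} by $O\bigl((hN)^{1/2}R_k(\alpha)\bigr)$. Since $hN=O(1)$, the claim follows from Theorems \ref{th1} and \ref{th2}.
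\end{proof}

\section{Preliminary steps of the proof}

From now on logarithms are to base $2$. We write $\|K\|_p$ for the Schatten norm of a matrix, that is, the $\ell^p$ norm of its singular values. We fix $q\ge4$ and put
$$
\delta'=\min(\delta_1,\delta_2),\qquad \kappa_0=\frac\delta2+\frac{\delta'}q\ \ge\ \frac{\delta_1}2+\frac{\delta_2}q .
$$
Unless other dependence is indicated, constants depend only on the bases, the alphabets, $\alpha$ and $q$.

We need two facts about matrices. The second one is a relative of King's inequality \cite{Ki}.

\begin{lemma}\label{lem:mat}
{\rm(i)} If $\xi_i,\zeta_j$ are real and $\max_i|\xi_i|\cdot\max_j|\zeta_j|\le D$, then
$$
\bigl\|\bigl(K(i,j)\,\e(\xi_i\zeta_j)\bigr)\bigr\|_q\le\exp(2\pi D)\,\|K\|_q .
$$
{\rm(ii)} If $K\bigl((i,i'),(j,j')\bigr)=U(i,j)\,V_i(i',j')$, then $\|K\|_q\le\|U\|_q\max_i\|V_i\|_q$.
\end{lemma}

\begin{proof}
(i) Expand the exponential. The $n$-th term is $K$ multiplied on both sides by diagonal matrices, and its norm is at most $(2\pi D)^n\|K\|_q/n!$.

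(ii) The inequality is clear for the norm $\|\cdot\|_2$. For the operator norm, given $g(j,j')$, let $g_i=\sum_jU(i,j)g(j,\cdot)$. Then
$$
\|Kg\|^2=\sum_i\|V_ig_i\|^2\le\max_i\|V_i\|^2\,\|U\|^2\|g\|^2 .
$$
To interpolate, normalize so that $\|U\|_q=\max_i\|V_i\|_q=1$, and replace every non-zero singular value $\lambda$ of $U$ and of the $V_i$ by $\lambda^{qz/2}$. This gives an analytic family $K_z$ with $K_{2/q}=K$. We have $\|K_z\|\le1$ for $\operatorname{Re}z=0$ and $\|K_z\|_2\le1$ for $\operatorname{Re}z=1$. The three lines theorem for Schatten norms gives $\|K\|_q\le1$.
\end{proof}

For real $s\le t$ we collect the positions and the frequencies which belong to the scales between $s$ and $t$:
\begin{align*}
X(s,t)&=\Bigl\{\sum_{i\in\Z:\ 2^s<M_1^i\le2^t}a_iM_1^{-i}:\ a_i\in\Ak_1\Bigr\},\\
Y(s,t)&=\Bigl\{\alpha\sum_{j\in\Z:\ 2^s\le M_2^j<2^t}b_jM_2^{j}:\ b_j\in\Ak_2\Bigr\}.
\end{align*}
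An empty sum is zero. We have
\begin{equation}\label{size}
\begin{aligned}
X(s,t)&\subset[0,M_12^{-s}),&\qquad |X(s,t)|&\asymp2^{\delta_1(t-s)},\\
Y(s,t)&\subset[0,\alpha M_22^t),& |Y(s,t)|&\asymp2^{\delta_2(t-s)}.
\end{aligned}
\end{equation}
If $s_0\le s\le s_1$, every element of $X(s_0,s_1)$ is uniquely a sum $x'+x''$ with $x'\in X(s_0,s)$ and $x''\in X(s,s_1)$. The same holds for $Y$. Let
$$
T(s,t)=\bigl(\e(xy)\bigr)_{x\in X(s,t),\ y\in Y(s,t)},
$$
so that $R_k(\alpha)=N^{-1/2}\|T(0,\log N)\|$.

We shall also need positions distributed in other ways. For a finitely supported positive measure $\mu$ on $\R$, let $\widehat\mu(v)=\int\e(xv)\,d\mu(x)$ and
$$
G_{s,t}(\mu)=\bigl(\widehat\mu(y_2-y_1)\bigr)_{y_1,y_2\in Y(s,t)},\qquad
\Nk_{s,t}(\mu)=\|G_{s,t}(\mu)\|_{q/2}^{1/2}.
$$
Suppose that $\mu=\sum_ip_i\delta_{\xi_i}$, with repetitions allowed. Then $G_{s,t}(\mu)$ is the Gram matrix of the columns of $\bigl(\sqrt{p_i}\,\e(\xi_iy)\bigr)$, so $\Nk_{s,t}(\mu)$ is the norm $\|\cdot\|_q$ of the latter matrix. In particular, the counting measure $\chi_{s,t}$ on $X(s,t)$ satisfies $\Nk_{s,t}(\chi_{s,t})=\|T(s,t)\|_q$. The matrix $G_{s,t}(\mu)$ is linear in $\mu$, and translating $\mu$ conjugates it by a diagonal unitary matrix. Hence
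\begin{equation}\label{conv}
\Nk_{s,t}(\mu*\nu)^2\le\nu(\R)\,\Nk_{s,t}(\mu)^2
\end{equation}
for every finitely supported positive measure $\nu$.

The next lemma takes the place of the product formula for a Fourier transform. Put $C_0=\exp\bigl(2\pi(M_1+2)\alpha M_2\bigr)$.

\begin{lemma}\label{lem:cut}
Let $s_0\le s\le s_1$, and let $\mu=\sum_ip_i\,\delta_{\xi_i}*\mu_i$, where each $\mu_i$ is supported in $\{|x|\le(M_1+2)2^{-s}\}$. Then
$$
\Nk_{s_0,s_1}(\mu)\le C_0\ \Nk_{s_0,s}\Bigl(\sum_ip_i\delta_{\xi_i}\Bigr)\ \max_i\Nk_{s,s_1}(\mu_i).
$$
\end{lemma}

\begin{proof}
Write $\mu_i=\sum_{i'}p_{ii'}\delta_{\xi_{ii'}}$, adding zero weights so that the range of $i'$ does not depend on $i$. For $y'\in Y(s_0,s)$ and $y''\in Y(s,s_1)$, the relevant matrix entry is
$$
\bigl[\sqrt{p_i}\,\e(\xi_iy')\bigr]\cdot\bigl[\sqrt{p_{ii'}}\,\e(\xi_{ii'}y'')\,\e(\xi_iy'')\bigr]\cdot\e(\xi_{ii'}y').
$$
By \eqref{size} and Lemma \ref{lem:mat}(i), the last factor can be removed at the cost of $C_0$. Now apply Lemma \ref{lem:mat}(ii). The factor $\e(\xi_iy'')$ multiplies $V_i$ by a diagonal unitary matrix, so it does not affect $\|V_i\|_q$.
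\end{proof}

In particular,
\begin{equation}\label{sub}
\|T(s_0,s_1)\|_q\le C_0\,\|T(s_0,s)\|_q\,\|T(s,s_1)\|_q .
\end{equation}
For real $n\ge0$ define $\Phi(n)=\sup_s\|T(s,s+n)\|_q$. The function $\log(C_0\Phi)$ is non-negative, locally bounded and subadditive. Therefore the limit
$$
\kappa=\lim_{n\to\infty}\frac{\log\Phi(n)}{n}
$$
exists, and for each $\eps>0$ there is $C_\eps\ge1$ with
\begin{equation}\label{Phi}
\Phi(n)\le C_\eps\,2^{(\kappa+\eps)n},\qquad n\ge0 .
\end{equation}
Also $\kappa\le1$, because $\|T\|_q\le\|T\|_2$.

\begin{lemma}[Reduction]\label{lem:red}
If $\kappa\le\kappa_0$ for every $q\ge4$, then for each $\eps>0$ the estimate \eqref{main} holds uniformly in a neighbourhood of $\alpha$.
\end{lemma}

\begin{proof}
Take $q>2/\eps$, and then $n$ so large that $C_0\Phi(n)<2^{(\delta/2+\eps)n}$. The matrices $T(s,s+n)$ have bounded size, and their entries have the form $\e(\alpha z)$ with $|z|\le M_1M_22^n$. So $C_0\Phi(n)$ is continuous in $\alpha$, and the strict inequality persists in a neighbourhood. In this neighbourhood \eqref{sub} gives
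$$
\|T(0,t)\|\le\|T(0,t)\|_q\le C2^{(\delta/2+\eps)t}.
$$
Put $t=\log N$ and recall \eqref{lower}.
\end{proof}

The uniformity in Theorem \ref{th2} follows from this by compactness.

\section{Proof of Theorems \ref{th1} and \ref{th2}}

For the rest of the paper we assume, aiming at a contradiction, that
$$
\gamma:=\kappa-\kappa_0>0 .
$$

We begin by defining the scales at which the two Cantor sets do not resonate. Let $i(s)=\lfloor s/\log M_1\rfloor$ and $j(s)=\lceil s/\log M_2\rceil$. Then
\begin{equation}\label{latt}
X(s-m,s)\subset M_1^{-i(s)}\Z,\qquad Y(s,s+m)\subset\alpha M_2^{j(s)}\Z .
\end{equation}
Put
$$
\omega(s)=\alpha M_2^{j(s)}M_1^{-i(s)},\qquad
Z(\omega,m)=\#\bigl\{u\in\Z:\ |u|<M_12^m,\ \|\omega u\|_{\R/\Z}\le2^{-m}\bigr\},
$$
where $\|\cdot\|_{\R/\Z}$ is the distance to the nearest integer. We call $s$ \emph{$m$-good} if $Z(\omega(s),m)\le m$. The theorems will follow from two propositions.

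\begin{prop}\label{prop:good}
Under the assumptions of either theorem, there are arbitrarily large $m$ with the following property. If $L$ is large enough in terms of $m$, then every interval of length $L$ contains at least $L/(8m)$ intervals $[s-m,s+m]$ with disjoint interiors and $m$-good centres.
\end{prop}

\begin{prop}\label{prop:gain}
There is $c>0$ such that for all large $m$ and all $m$-good $s$,
$$
\|T(s-m,s+m)\|_q\le2^{(2\kappa-c)m}.
$$
\end{prop}

\begin{proof}[Derivation of Theorems \ref{th1} and \ref{th2}]
Let $\eps=c/32$. Take $m$ from Proposition \ref{prop:good}, so large that Proposition \ref{prop:gain} applies and $C_0^2C_\eps\le2^{cm/2}$. An interval of large length $L$ can be cut into $p\ge L/(8m)$ intervals of length $2m$ with good centres, and $p+1$ gaps. We use \eqref{sub} at every cut and \eqref{Phi} on the gaps, and obtain
$$
\Phi(L)\le C_\eps(C_0^2C_\eps)^p\,2^{(\kappa+\eps)L-cmp}\le C_\eps2^{(\kappa+\eps-c/16)L}.
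$$
This contradicts the definition of $\kappa$. Hence $\kappa\le\kappa_0$, and Lemma \ref{lem:red} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:good}]
First let $M_1=M_2=M$, with $\alpha$ irrational. Let $b$ be a large denominator of a continued fraction convergent of $\alpha$, so that $\|\alpha u\|_{\R/\Z}\ge1/(2b)$ for $0<|u|<b$. Choose $k$ with $M^{k-1}<b\le M^k$, and put $m=k\log M$. Among any $b$ consecutive integers $u$, at most five satisfy $\|\alpha u\|_{\R/\Z}\le2^{-m}$, because $2^{-m}\le1/b$. Thus $Z(\alpha,m)\le10M^2\le m$. If $s$ is a multiple of $2m$, then $\omega(s)=\alpha$, so $s$ is $m$-good. This proves the claim in the first case.

Now let $\log M_1/\log M_2$ be irrational. With braces denoting the fractional part,
$$
\omega(s)=\alpha\,M_1^{\{s/\log M_1\}}M_2^{\{-s/\log M_2\}}.
$$
By Weyl's theorem the pair of exponents equidistributes in $[0,1)^2$ as $s$ runs over a long interval, uniformly in the position of the interval. So $\omega(s)$ has a limiting distribution on $I=[\alpha,\alpha M_1M_2]$ with a bounded density.

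Each $u\ne0$ contributes $O(2^{-m})$ to $\int_IZ(\omega,m)\,d\omega$, so this integral is $O(1)$. The set $\{\omega\in I:Z(\omega,m)>m\}$ is a finite union of intervals, and its measure is $O(1/m)$. Therefore, for large $m$, the $m$-good points make up at least $3/4$ of every sufficiently long interval. Given an interval of length $L$, take a maximal $2m$-separated set of good points at distance at least $m$ from its ends. For large $L$ it has at least $\frac34(L-2m)/(4m)\ge L/(8m)$ elements.
\end{proof}

For Proposition \ref{prop:gain} we decompose $T=T(s,s+m)$ according to its singular values. For $\lambda\in\{1,2,4,\dots\}$, let $T_\lambda$ be the part of the singular value decomposition of $T$ with singular values in $(\lambda,2\lambda]$. Let $P'$ and $P$ be the orthogonal projections onto the ranges of $T_\lambda$ and $T_\lambda^*$. They act on $\ell^2(X(s,s+m))$ and $\ell^2(Y(s,s+m))$ respectively, and have the same rank $r$. We have
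\begin{equation}\label{piece}
\lambda^2P\le T^*T,\qquad\lambda^2P'\le TT^*,\qquad r\lambda^q\le\|T_\lambda\|_q^q\le r(2\lambda)^q .
\end{equation}
We say that the piece $T_\lambda$ is \emph{$\eta$-heavy} if $\|T_\lambda\|_q\ge2^{(\kappa-\eta)m}$.

Let $D_\varphi$ be the operator of multiplication by $\e(\varphi y)$ on $\ell^2(Y(s,s+m))$. The \emph{overlap function} of a non-zero piece is
\begin{equation}\label{overlap}
f(\varphi)=\frac1r\tr\bigl(PD_\varphi^*PD_\varphi\bigr)=\frac1r\sum_{y_1,y_2}|P(y_1,y_2)|^2\,\e\bigl(\varphi(y_2-y_1)\bigr).
\end{equation}
The first expression shows that $f\ge0$. The second shows that $f$ is the Fourier transform of a probability measure, so $f\le1$. The following statement is our version of the Erd\H{o}s--Kahane estimate. It is proved in Section \ref{sec:EK}.

\begin{prop}\label{prop:EK}
For every $\sigma\in(0,1]$ there is $\eta\in(0,\gamma/4]$ such that the following holds for all large $m$ and all $s$. If $f$ is the overlap function of an $\eta$-heavy piece of $T(s,s+m)$, and $I$ is a half-open interval of length $2^{-s}$, then the set
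$$
\Lambda=\{\varphi\in I:\ f(\varphi)\ge2^{-\eta m}\}
$$
can be covered by at most $2^{\sigma m}$ intervals of length $2^{-s-m}$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:gain}]
Take $\eta$ from Proposition \ref{prop:EK} with $\sigma=\gamma/2$. Below, heavy means $\eta$-heavy, and $m$ is large.

\emph{Step 1: heavy pieces are spread out.} Consider a heavy piece of a matrix $T=T(t,t+m)$. We have $r\lambda^2\le\|T\|_2^2=O(2^{(\delta+\delta')m})$ and $r(2\lambda)^q\ge2^{q(\kappa-\eta)m}$. Divide the second inequality by the first, and use
$$
q\kappa_0-\delta-\delta'=(q-2)\delta/2,\qquad\eta\le\gamma/4 .
$$
This gives $\lambda^2\ge C^{-1}2^{(\delta+3\gamma/2)m}$. The diagonal entries of $TT^*$ are $O(2^{\delta m})$, so \eqref{piece} yields
\begin{equation}\label{diag}
P'(x,x)\le2^{-\gamma m}\quad\text{for all }x .
\end{equation}

\emph{Step 2: reduction to heavy pieces.} Let $T'=T(s-m,s)$ and $T''=T(s,s+m)$. For matrices $U,V$ indexed like $T',T''$, define
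$$
K(U,V)\bigl((x',x''),(y',y'')\bigr)=U(x',y')\,\e(x'y'')\,V(x'',y'').
$$
The matrix $T(s-m,s+m)$ is obtained from $K(T',T'')$ by multiplying the entries by $\e(x''y')$. By Lemma \ref{lem:mat},
$$
\|T(s-m,s+m)\|_q\le C_0\|K(T',T'')\|_q,\qquad\|K(U,V)\|_q\le\|U\|_q\|V\|_q .
$$
Each of $T',T''$ is a sum of $O(m)$ pieces and a remainder with singular values at most $1$. For the remainder, $\|\cdot\|_q=O(2^{\delta'm/q})$, which is less than $2^{(\kappa-\eta)m}$. Since $K$ is bilinear, we get
\begin{equation}\label{split}
\|T(s-m,s+m)\|_q\le Cm^2\Bigl(2^{(\kappa-\eta)m}\Phi(m)+\max_{U,V}\|K(U,V)\|_q\Bigr),
\end{equation}
where $U$ and $V$ run over the heavy pieces of $T'$ and $T''$.

\emph{Step 3: a fourth moment.} Fix such $U,V$, with parameters $\lambda_1,r_1$ and $\lambda_2,r_2$. Let $P'$ be the projection onto the range of $U$. Let $P$ be the projection onto the range of $V^*$, and let $f$ be the overlap function of $V$. Denote by $D$ the multiplication by $\e(x'y'')$ on $\ell^2(X(s-m,s))\otimes\ell^2(Y(s,s+m))$. Then
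$$
K(U,V)=(\mathrm{Id}\otimes V)\,W\,(U\otimes\mathrm{Id}),\qquad W=(\mathrm{Id}\otimes P)\,D\,(P'\otimes\mathrm{Id}).
$$
As $\|W\|\le1$ and $q\ge4$,
\begin{equation}\label{KW}
\|K(U,V)\|_q^q\le(4\lambda_1\lambda_2)^q\,\|W\|_4^4 .
\end{equation}
The operator $D^*(\mathrm{Id}\otimes P)D$ is block diagonal, with blocks $D_x^*PD_x$ for $x\in X(s-m,s)$. Therefore
\begin{equation}\label{four}
\|W\|_4^4=\tr\bigl[(W^*W)^2\bigr]=r_2\sum_{x_1,x_2}|P'(x_1,x_2)|^2f(x_2-x_1).
\end{equation}

\emph{Step 4: counting near-integers.} Fix $x_1$. We claim that
\begin{equation}\label{count}
\#\bigl\{x_2\in X(s-m,s):\ f(x_2-x_1)\ge2^{-\eta m}\bigr\}\le Cm\,2^{\gamma m/2}.
\end{equation}
Put $\Delta=\alpha M_2^{j(s)}$, so that $\Delta\asymp2^s$. By \eqref{latt}, the function $f$ has period $1/\Delta$. Proposition \ref{prop:EK} then provides $O(2^{\gamma m/2})$ arcs of length $2^{-m}$ in $\R/\Z$ which contain $\Delta\varphi$ whenever $f(\varphi)\ge2^{-\eta m}$.

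By \eqref{size} and \eqref{latt}, $x_2=uM_1^{-i(s)}$ with an integer $0\le u<M_12^m$, and $\Delta x_2=\omega(s)u$. If $\Delta(x_2-x_1)$ lies in the same arc for two values $u,u'$, then $\|\omega(s)(u-u')\|_{\R/\Z}\le2^{-m}$. Since $s$ is $m$-good, each arc accounts for at most $m$ values. This proves \eqref{count}.

Now use $\sum|P'(x_1,x_2)|^2=\tr P'=r_1$, together with
$$
|P'(x_1,x_2)|^2\le P'(x_1,x_1)P'(x_2,x_2)\le P'(x_1,x_1)\,2^{-\gamma m},
$$
which follows from \eqref{diag}. By \eqref{four} and \eqref{count},
$$
\|W\|_4^4\le r_1r_2\bigl(2^{-\eta m}+Cm\,2^{-\gamma m/2}\bigr)\le2r_1r_2\,2^{-\eta m}.
$$
In view of \eqref{KW} and \eqref{piece}, we obtain $\|K(U,V)\|_q\le C2^{-\eta m/q}\Phi(m)^2$. Substitute this in \eqref{split} and recall that $\Phi(m)=2^{(\kappa+o(1))m}$. The proposition follows with $c=\eta/(2q)$.
\end{proof}

\section{Proof of Proposition \ref{prop:EK}}\label{sec:EK}

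If $\Lambda$ is large, its digits branch at a positive proportion of the scales. We translate $X(s,s+m)$ by a sum of many random elements of $\pm\Lambda$ and average. Because $f$ is large on $\Lambda$, this hardly decreases the Schatten norm. On the other hand, each branching scale decreases it by a definite factor.

\subsection{The count}
Let $Q\ge3$ be an integer. We say that a set $\Lambda\subset\R$ \emph{carries} a set of positive integers $J=\{j_1<\dots<j_p\}$ if there are points $\varphi_\bz\in\Lambda$, $\bz\in\{0,1\}^p$, such that
$$
Q^{-j_k}\le|\varphi_\bz-\varphi_{\bz'}|\le Q^{1-j_k}
$$
whenever $\bz$ and $\bz'$ first differ in the $k$-th place. Every non-empty set carries $\emptyset$. A subset of a carried set is carried, as one sees by freezing the unwanted coordinates.

The following lemma resembles the Erd\H{o}s--Kahane count. Its proof is a Sauer--Shelah induction for trees; compare \cite{PST}.

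\begin{lemma}\label{lem:tree}
Suppose that $\Lambda\subset[0,1)$ carries no subset of $\{1,\dots,n\}$ with more than $p$ elements. Then $\Lambda$ meets at most $4^nQ^p$ of the intervals $[iQ^{-n},(i+1)Q^{-n})$.
\end{lemma}

\begin{proof}
For a $Q$-adic interval $E$ of generation $g\le n$, let $n(E)$ be the number of its subintervals of generation $n$ that meet $\Lambda$. Let $S(E)=\sum_JQ^{|J|}$, where the sum is over the sets $J\subset\{g+1,\dots,n\}$ carried by $\Lambda\cap E$. We claim that $n(E)\le2^{n-g}S(E)$.

For $g=n$ the two sides are equal. Let $g<n$, and suppose that $J\subset\{g+2,\dots,n\}$ is carried by $\Lambda\cap E'$ for exactly $t\ge1$ of the $Q$ children $E'$ of $E$. Then $\Lambda\cap E$ carries $J$. If $t\ge3$, two of these children are not adjacent, so $\Lambda\cap E$ also carries $J\cup\{g+1\}$. Now $tQ^{|J|}\le2Q^{|J|}$ for $t\le2$, and $tQ^{|J|}\le Q^{|J|+1}$ in general. Hence $\sum_{E'}S(E')\le2S(E)$, and the claim follows by downward induction on $g$. Finally, $S([0,1))\le2^nQ^p$.
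\end{proof}

\subsection{The penalty for one branching}
Put $B=1+\alpha M_2$.

\begin{lemma}\label{lem:local}
There is a constant $C_1$, independent of $Q$, such that the following holds for all integers $\ell\ge\ell_0(Q)$ and all $t\in\R$. Let $w=2^\ell$, and let $d_1,\dots,d_{2w}$ be real numbers with
\begin{equation}\label{incr}
\frac{2^{-t}}{2BQ}\le|d_a|\le\frac{2^{-t}}{2B}.
\end{equation}
Let $\nu$ be the law of $\sum_az_ad_a$, where the $z_a$ are independent and uniform on $\{0,1\}$. Then
$$
\Nk_{t-\ell,t}(\chi_{t-\ell,t}*\nu)\le C_1\,2^{\kappa_0\ell/3}\,\Phi(2\ell/3).
$$
\end{lemma}

\begin{proof}
Let $v$ be a difference of two points of $Y(t-\ell,t)$. Then $|v|\le B2^t$, so $|d_av|\le\frac12$. Since $\cos x\le\exp(-x^2/2)$ for $|x|\le\pi/2$,
\begin{equation}\label{gauss}
|\widehat\nu(v)|=\prod_a\cos(\pi d_av)\le\exp\bigl(-2^\ell(2^{-t}v)^2/(BQ)^2\bigr).
\end{equation}
Put $t'=t-\ell/3$ and $\Delta=\alpha M_2^{j(t')}\ge\alpha2^{t'}$. Write $y\in Y(t-\ell,t)$ as $y'+y''$, where
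$$
y'\in Y(t-\ell,t')\subset[0,\Delta),\qquad y''\in Y(t',t)\subset\Delta\Z .
$$
Divide the points $y$ into two classes according to the parity of $y''/\Delta$. Let $G$ be the restriction of $G_{t-\ell,t}(\chi_{t-\ell,t}*\nu)$ to one class. Splitting the columns of the underlying matrix in the same way, we see that it suffices to bound $\|G\|_{q/2}^{1/2}$ for each class.

If $y_1,y_2$ are in the same class and $y_1''\ne y_2''$, then $|y_2-y_1|\ge\Delta$. By \eqref{gauss}, the corresponding entry of $G$ is at most
$$
C2^\ell\exp\bigl(-\alpha^22^{\ell/3}/(BQ)^2\bigr)
$$
in modulus. There are $O(4^\ell)$ such entries, so their moduli add up to at most $1$ for $\ell\ge\ell_0(Q)$.

The remaining entries form at most $|Y(t',t)|$ diagonal blocks, each equal to $G_{t-\ell,t'}(\chi_{t-\ell,t}*\nu)$. Since $\chi_{t-\ell,t}=\chi_{t-\ell,t'}*\chi_{t',t}$, inequality \eqref{conv} bounds the norm $\|\cdot\|_{q/2}$ of one block by $|X(t',t)|\,\Phi(2\ell/3)^2$. Thus
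$$
\|G\|_{q/2}\le|Y(t',t)|^{2/q}\,|X(t',t)|\,\Phi(2\ell/3)^2+1 .
$$
The lemma follows from \eqref{size}, since $\Phi\ge1$ and $\delta_1/2+\delta_2/q\le\kappa_0$.
\end{proof}

\subsection{Beginning of the proof}
Given $\sigma\in(0,1]$, we choose the parameters in the following order. Let $Q=2^g$, with an integer $g\ge4/\sigma$, and let $\eps=\gamma\sigma/36$. Let $\ell\ge\ell_0(Q)$ be a multiple of $g$ so large that
\begin{equation}\label{ell}
C_0^2C_1C_\eps^2\le2^{\gamma\ell/6}.
\end{equation}
Finally, put
$$
w=2^\ell,\qquad\eta=\frac{\gamma\sigma}{72(w+1)} .
$$
None of these parameters depends on $m$ or $s$.

Suppose that $m$ is large and that $\Lambda$ cannot be covered as claimed. Map $I$ onto $[0,1)$ by a translation and a dilation by $2^s$, and let $n=\lfloor m/g\rfloor$. The image of $\Lambda$ meets at least
$$
2^{\sigma m}/Q\ge Q^{\sigma n-1}\ge4^nQ^{\sigma n/2-1}
$$
of the $Q$-adic intervals of generation $n$. By Lemma \ref{lem:tree}, it carries a set $J\subset\{1,\dots,n\}$ with $|J|\ge\sigma n/2-1$.

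To $j\in J$ we attach the scale $s+g(j-1)-\log(2B)$, which is at most $s+m$. Discard the boundedly many $j$ whose scale is below $s+\ell$, and keep every $(\ell/g)$-th of the others. We are left with scales $t_1<\dots<t_p\le s+m$ such that, with $t_0=s$,
\begin{equation}\label{scales}
t_k-t_{k-1}\ge\ell\quad(1\le k\le p),\qquad p\ge\frac{\sigma m}{3\ell}.
\end{equation}
We also have points $\varphi_\bz\in\Lambda$, $\bz\in\{0,1\}^p$, associated with these scales. Define
$$
d_k(\bz)=\varphi_{(z_1,\dots,z_{k-1},1,0,\dots,0)}-\varphi_{(z_1,\dots,z_{k-1},0,0,\dots,0)} .
$$
This number depends only on $z_1,\dots,z_{k-1}$, and it satisfies \eqref{incr} with $t=t_k$. By telescoping,
$$
\varphi_\bz=\varphi_{(0,\dots,0)}+\sum_{k=1}^pz_kd_k(\bz).
$$

Let $\bz^1,\dots,\bz^{2w}$ be independent and uniform on $\{0,1\}^p$. Let $\rho$ be the law of $\varphi_{\bz^1}$, and let $\nu$ be the law of
$$
\sum_{a\le w}\varphi_{\bz^a}-\sum_{a>w}\varphi_{\bz^a}=\psi_1+\dots+\psi_p,\qquad\text{where}\quad\psi_k=\sum_{a=1}^{2w}\pm z_k^a\,d_k(\bz^a).
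$$
Here the sign is plus for $a\le w$ and minus for $a>w$. We call $z_k^1,\dots,z_k^{2w}$ the \emph{bits of level $k$}. Conditionally on the bits of lower levels, $\psi_k$ has a law of the kind considered in Lemma \ref{lem:local}, with $t=t_k$. Moreover $|\psi_k|\le2^{\ell-t_k}$, and hence by \eqref{scales}
\begin{equation}\label{tail}
|\psi_k+\dots+\psi_p|\le2\cdot2^{-(t_k-\ell)} .
\end{equation}

\subsection{Conclusion of the proof}
Write $T=T(s,s+m)$. We estimate $\Nk:=\Nk_{s,s+m}(\chi_{s,s+m}*\nu)$ from both sides.

\emph{Lower bound.} We have $\Nk^2=\|G\|_{q/2}$, where $G=\int D_\varphi^*T^*TD_\varphi\,d\nu(\varphi)$. By H\"older's inequality, \eqref{piece} and \eqref{overlap},
$$
r^{1-2/q}\,\|G\|_{q/2}\ge\tr(PG)\ge\lambda^2r\int f\,d\nu .
$$
Write $f=\widehat\vartheta$, where $\vartheta$ is a probability measure. Since $\widehat\nu=|\widehat\rho\,|^{2w}$ and $\rho$ is supported on $\Lambda$, Jensen's inequality gives
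$$
\int f\,d\nu=\int|\widehat\rho\,|^{2w}\,d\vartheta\ge\Bigl|\int\widehat\rho\,d\vartheta\Bigr|^{2w}=\Bigl(\int f\,d\rho\Bigr)^{2w}\ge2^{-2w\eta m}.
$$
The piece is $\eta$-heavy, so $\lambda r^{1/q}\ge\frac12\,2^{(\kappa-\eta)m}$ by \eqref{piece}. Therefore
\begin{equation}\label{low}
\Nk\ge\tfrac12\,2^{(\kappa-(w+1)\eta)m}=\tfrac12\,2^{(\kappa-\gamma\sigma/72)m}.
\end{equation}

\emph{Upper bound.} Apply Lemma \ref{lem:cut} successively at the $2p$ points
$$
t_1-\ell,\ t_1,\ t_2-\ell,\ t_2,\ \dots,\ t_p-\ell,\ t_p .
$$
Consider the cut at a point $\tau$. The index $i$ in the lemma records the digits of $x$ in the range of scales that ends at $\tau$. When this range is $[t_k-\ell,t_k]$, the index also records the bits of level $k$, and $\xi_i$ includes the summand $\psi_k$. The measure $\mu_i$ is $\chi_{\tau,s+m}$ convolved with the conditional law of the sum of the remaining $\psi$'s. By \eqref{size}, \eqref{scales} and \eqref{tail}, it is supported in $\{|x|\le(M_1+2)2^{-\tau}\}$, as the lemma requires.

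Whatever the earlier bits are, each range $[t_k-\ell,t_k]$ contributes at most
$$
C_12^{\kappa_0\ell/3}\Phi(2\ell/3)\le C_1C_\eps\,2^{(\kappa+\eps)\ell-\gamma\ell/3},
$$
by Lemma \ref{lem:local} and \eqref{Phi}. Each of the other $p+1$ ranges, say of length $L$, contributes at most $\Phi(L)\le C_\eps2^{(\kappa+\eps)L}$. Multiplying these bounds and using \eqref{ell} and \eqref{scales}, we obtain
\begin{align*}
\Nk&\le C_\eps\bigl(C_0^2C_1C_\eps^2\bigr)^p\,2^{(\kappa+\eps)m-\gamma\ell p/3}\le C_\eps\,2^{(\kappa+\eps)m-\gamma\ell p/6}\\
&\le C_\eps\,2^{(\kappa+\eps-\gamma\sigma/18)m}=C_\eps\,2^{(\kappa-\gamma\sigma/36)m}.
\end{align*}
For large $m$ this contradicts \eqref{low}. Proposition \ref{prop:EK} is proved, and with it Proposition \ref{prop:gain} and Theorems \ref{th1} and \ref{th2}. \qed

\end{document}
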